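\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{theor}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Aa}{\boldsymbol a}
\newcommand{\Ac}{\bar{\mathcal A}}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Ld}{\mathrm L}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dN}{\operatorname{d}_{\mathcal N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Pathwise fluctuations to all orders]{Pathwise theory of fluctuations to all orders\\in stochastic homogenization}
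\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For divergence-form elliptic equations driven by a Gaussian field with integrable correlations, Duerinckx and Otto approximated the fluctuations of macroscopic observables pathwise, to order $\e^d$, by a linear expression in finitely many stationary fields. We continue this description to all orders under the same hypotheses. For every $m$, observables agree with a polynomial of degree $m$ in finitely many quasi-local stationary fields up to an error $\e^{(m+1)d/2}$. This rate is attained whenever the leading fluctuations are non-degenerate, and at the price of logarithms the fields can be taken independent of $\e$. The polynomial is computed from a hierarchy of constant-coefficient equations. The construction also gives a two-scale expansion of arbitrary accuracy in the energy norm and exhibits a non-Gaussian correction at order $\e^d$. Finally, we remove all logarithms from the normal approximation of higher-order commutators.
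\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General overview}
Let $d\ge2$ and let $\Aa$ be a stationary random field of $d\times d$ matrices with $|\Aa e|\le|e|$ and $e\cdot\Aa e\ge\lambda|e|^2$ for all $e\in\R^d$, where $\lambda>0$. For deterministic vector fields $f,g$, we are interested in the observable $\int g\cdot\nabla u_\e$, where $\nabla u_\e\in\Ld^2(\R^d)^d$ solves
\[-\nabla\cdot\Aa(\tfrac\cdot\e)\nabla u_\e=\nabla\cdot f.\]
We write $\bar\Aa$ for the homogenized matrix, and $\bar u,\bar v$ for the solutions of $-\nabla\cdot\bar\Aa\nabla\bar u=\nabla\cdot f$ and $-\nabla\cdot\bar\Aa^*\nabla\bar v=\nabla\cdot g$.

The observable has Gaussian fluctuations of size $\e^{d/2}$, as shown by Gu and Mourrat~\cite{GM}. Duerinckx, Gloria, and Otto~\cite{DGO} proved that these fluctuations are close, on the same probability space, to averages of one stationary field, the standard homogenization commutator (see also~\cite{AKM,GO}). Duerinckx and Otto~\cite{DO} then constructed higher-order commutators and reduced the error to $\e^d$, times $|\log\e|^{1/2}$ for even $d$. Their theory stops there, because correctors of order $\ge\frac d2$ are not stationary. For the same reason, two-scale expansions in the energy norm stop at $\e^{d/2}$, cf.~\cite{Gu,BFFO,DO}. Higher accuracy is known for ensemble averages, and in a distributional sense on the probability space: see~\cite{D}, and~\cite{B,BL} for small contrast. Those results give no finer approximation in $\Ld^p(\Omega)$.

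The threshold $\e^d$ has a simple explanation. The commutator $(\Aa(\frac\cdot\e)-\bar\Aa)\nabla u_\e$ depends linearly on $\nabla\bar u$, and the pathwise theory approximates this linear map by a random \emph{differential} operator. But a fluctuation near $y$ creates a field of size $\e^{d/2}$ near a distant point $x$, where it meets a second fluctuation. This effect is of size $\e^d$, quadratic, and nonlocal. It suggests a multiple scattering series, whose $j$th term is a chain of $j$ commutators joined by homogenized Helmholtz projections. The difficulty is that such a chain is much larger than $\e^{jd/2}$, owing to the configurations in which some of its points are close.

We show that all these contributions can be compensated by further stationary differential operators, whose coefficients depend on the medium in an essentially local way. This gives a pathwise expansion in powers of $\e^{d/2}$, to any order, with no assumption on correlations beyond integrability.

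\subsection{Main results}
Our hypotheses are those of~\cite{DO}. We take $\Aa=a_0(G)$ with $a_0\in C^2_b(\R^\kappa)^{d\times d}$ and $G=c_0*\xi$. Here $\xi$ is an $\R^\kappa$-valued white noise, which generates the $\sigma$-algebra, and $c_0$ is even with
\begin{equation}\label{eq:c0}
\int_{\R^d}\Big(\sup_{B(x)}|c_0|\Big)dx\le1.
\end{equation}
Let $D$ be the Malliavin derivative with respect to $\xi$. We abbreviate $\|\cdot\|_p=\|\cdot\|_{\Ld^p(\Omega)}$ and $\Ld^q\Ld^p=\Ld^q(\R^d;\Ld^p(\Omega))$. A stationary field $Y$ is called \emph{quasi-local} if
\begin{equation}\label{eq:ql}
\|Y(0)\|_p+\|DY(0)\|_{\Ld^2\Ld^p}+\|DY(0)\|_{\Ld^1\Ld^p}<\infty\qquad\text{for all }2\le p<\infty.
\end{equation}
A \emph{stationary differential operator} is a finite sum $M=\sum_\alpha M^\alpha\nabla^\alpha$ with stationary matrix fields $M^\alpha$. Its rescaling is $M_\e=\sum_\alpha\e^{|\alpha|}M^\alpha(\frac\cdot\e)\nabla^\alpha$.

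Fix a radial $\chi\in C_c^\infty(B_2;[0,1])$ with $\chi=1$ on $B_1$. Let $P_L$ be the Fourier multiplier with symbol $\chi(Lk)$, and let $\rho_L$ be its kernel. A real matrix polynomial $\Ac$ and a number $L_0\ge2$ are called \emph{admissible} if
\[\deg\Ac\le\tfrac d2,\qquad\Ac(0)=\bar\Aa,\qquad|\Ac(ik)-\bar\Aa|\le\tfrac\lambda2\quad\text{for }|k|\le\tfrac4{L_0}.\]
Given these and stationary differential operators $(M_j)_{j\ge1}$, consider the hierarchy
\begin{equation}\label{eq:hier}
\begin{aligned}
-\nabla\cdot\Ac(\e\nabla)\nabla U^0_\e&=\nabla\cdot P_{\e L_0}f,\\
-\nabla\cdot\Ac(\e\nabla)\nabla U^j_\e&=\nabla\cdot P_{\e L_0}\sum_{i=1}^jM_{i,\e}\nabla U_\e^{j-i},\qquad j\ge1.
\end{aligned}
\end{equation}
It is solved uniquely among $\Ld^2$ gradients with Fourier support in $\{|k|\le2/(\e L_0)\}$. Thus $\nabla U^j_\e$ is a polynomial of degree at most $j$ in the coefficients of $M_1,\dots,M_j$.

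The operators that we construct depend on a reference scale $\Lambda\in\{1,2,4,\dots\}$, at which certain logarithmically divergent sums are truncated. We set
\[\theta_L:=1+|\log_2(L/\Lambda)|.\]
The choice $\Lambda=1$ gives operators independent of $\e$. The choice $\Lambda\simeq1/\e$ gives $\theta_{1/\e}\simeq1$.

\begin{theor}\label{th:main}
There exist an admissible pair $(\Ac,L_0)$ and, for each $\Lambda$, stationary differential operators $(M_j)_{j\ge1}$ and $(E_j)_{j\ge0}$, with $M_j,E_j$ of order at most $(j+1)\frac d2$, such that the following hold. Let $m\ge0$, $s=(m+1)\frac d2+1$, $2\le p<\infty$, and $0<\e\le\frac12$.
\begin{enumerate}[(i)]
\item \emph{Expansion of observables:} For all $f,g\in H^s(\R^d)^d$, uniformly in $\Lambda$,
\[\Big\|\int g\cdot\nabla\Big(u_\e-\sum_{j=0}^mU^j_\e\Big)\Big\|_p\lesssim\e^{(m+1)\frac d2}\,\theta_{1/\e}^{(2m-1)_+}\,\|f\|_{H^s}\|g\|_{H^s}.\]
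\item \emph{Two-scale expansion:} For all $f\in H^s(\R^d)^d$, uniformly in $\Lambda$,
\[\Big\|\nabla u_\e-\sum_{i+j\le m}E_{i,\e}\nabla U^j_\e\Big\|_{\Ld^p(\Omega;\Ld^2(\R^d))}\lesssim\e^{(m+1)\frac d2}\,\theta_{1/\e}^{2m+1}\,\|f\|_{H^s}.\]
\item \emph{Locality:} The coefficients $M_j^\alpha$ are smooth and quasi-local, and their norms~\eqref{eq:ql} are $\lesssim\theta_1^{2j-1}$. For fixed $\Lambda$, the fields $\e^{-d/2}(M_j^\alpha-\E M_j^\alpha)(\frac\cdot\e)$ converge jointly in law to Gaussian white noises. The coefficient $Y:=M_1^0$ is centered and does not depend on $\Lambda$. We denote its limit by $\Gamma$.
\smallskip
\item \emph{Optimality:} If $\Gamma\ne0$, then for every $m\ge0$ there are $f,g\in C_c^\infty(\R^d)^d$ with
\[\limsup_{\Lambda=1/\e\uparrow\infty}\ \e^{-(m+1)d}\,\Var\Big[\int g\cdot\nabla\Big(u_\e-\sum_{j=0}^mU^j_\e\Big)\Big]>0.\]
\item \emph{Normal approximation:} Let $f,g,\nabla\bar w\in C_c^\infty(\R^d)^d$ and $1\le n\le\lceil\frac d2\rceil$, and let $\Xi^{\circ,n}_\e$ be the standard commutator of~\cite[Definition~3.4]{DO}. For both $X=\e^{-d/2}\int g\cdot\nabla u_\e$ and $X=\e^{-d/2}\int g\cdot\Xi_\e^{\circ,n}[\nabla\bar w]$,
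\[\dN(X)\lesssim_{f,g,\bar w}\frac{\e^{d/2}}{\Var[X]}.\]
Here $\dN(X)$ is the sum of the $2$-Wasserstein and total variation distances from $(X-\E X)/\Var[X]^{1/2}$ to a standard Gaussian.
\end{enumerate}
\end{theor}

The case $m=1$ of~(i) is the analogue of~\cite[Theorem~1(i)--(ii) and Corollary~1]{DO} at their highest order, and it now includes the expectation. The case $m=0$ of~(ii) is the analogue of~\cite[Proposition~2.8]{DO}. Each further value of $m$ gains a factor $\e^{d/2}$. Item~(v) removes the factor $|\log\e|(|\log\e|\log^2|\log\e|)^{n(n-1)/(2d)}$ from~\cite[Theorem~1(iv)]{DO}; a logarithm is also present at first order in~\cite{DGO,DFG}.

The next result shows that $\Gamma\ne0$ is the usual non-degeneracy condition. It also exhibits a non-Gaussian correction at order $\e^d$, as anticipated in~\cite{DO}. Let $\bar K_0(x-y)$ be the kernel of $\bar K_0:=\nabla(-\nabla\cdot\bar\Aa\nabla)^{-1}\nabla\cdot$ away from the diagonal.

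\begin{cor}\label{cor}
Let $\Lambda=1$ and $f,g\in C_c^\infty(\R^d)^d$. Then $\e^{-d/2}\int g\cdot\nabla(u_\e-U^0_\e)$ converges in law to $\int\nabla\bar v\cdot\Gamma\nabla\bar u$. If $\nabla\bar u$ and $\nabla\bar v$ have disjoint compact supports, then, in law,
\[\e^{-d}\int g\cdot\nabla(u_\e-U_\e^0-U_\e^1)\ \longrightarrow\ \iint\nabla\bar v(x)\cdot\Gamma(dx)\,\bar K_0(x-y)\,\Gamma(dy)\nabla\bar u(y).\]
If $\Gamma\ne0$, this element of the second Wiener chaos is nonzero for some such $f,g$.
\end{cor}

The operators $M_j,E_j$ are not unique, and the expansions are only asymptotic. For $\Lambda=1$ we do not determine the best powers of the logarithm; in the two cases covered by~\cite{DO}, smaller powers are obtained there. We do not address the covariance expansion of~\cite[Theorem~1(iii)]{DO}, which uses stronger decay of correlations.

\subsection*{Outline of the article}
Section~\ref{sec:tools} lists the results that we quote. Items~(i)--(iv) use no higher-order corrector and rest on two ingredients.
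\begin{enumerate}[$\bullet$]
\item \emph{Localization} (Section~\ref{sec:loc}): a sequence of stationary operators whose increment at scale $L$ has size $L^{-\gamma}$ is a differential operator, up to an error of about the same size.
\item \emph{A quadratic flow} (Section~\ref{sec:flow}): when the equation is screened beyond scale $L$, the commutator has size $L^{-d/2}$, and its increments in $L$ are quadratic in the commutator itself.
\end{enumerate}
Each round of the two gains a factor $L^{-d/2}$, which proves~(i) and~(ii) in Section~\ref{sec:path}. Sections~\ref{sec:lim}, \ref{sec:opt}, and~\ref{sec:normal} treat~(iii) with the corollary, (iv), and~(v).

The commutator, seen as an operator, is the $T$-matrix of multiple scattering theory~\cite{ZD}. Producing counterterms by Taylor expansion along a flow is Polchinski's method~\cite{P}, brought to singular stochastic PDEs by Duch~\cite{Duch}. Scale-by-scale approximations of the first-order commutator appear in~\cite{AKM,GO}. For~(v) we use Chatterjee's second-order Poincar\'e argument~\cite{C} and, like Vidotto~\cite{V}, we avoid the operator norm of the second derivative.

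\subsection*{Notation}
\begin{enumerate}[$\bullet$]
\item Constants in $\lesssim$ may depend on $d,\lambda,a_0,c_0,\chi$ and on the orders and exponents involved, but never on $\e$ or on the scales $l,L,\Lambda$. These scales range over $\{1,2,4,\dots\}$.
\item $B_r(x)$ is the ball of center $x$ and radius $r$, with $B_r=B_r(0)$ and $B(x)=B_1(x)$. We set $[h]_q(x)=(\fint_{B(x)}|h|^q)^{1/q}$, with the supremum for $q=\infty$.
\item $\la x\ra=(1+|x|^2)^{1/2}$, and $\la\cdot,\cdot\ra$ is the scalar product of $\Ld^2(\R^d)$. The \emph{spectrum} of a function is the support of its Fourier transform.
\end{enumerate}

\section{Reminder on Malliavin calculus and annealed estimates}\label{sec:tools}

Let $\xi'$ be an independent copy of $\xi$, with expectation $\E'$, and let $\xi_t=e^{-t}\xi+\sqrt{1-e^{-2t}}\,\xi'$. For Malliavin differentiable $X,X'$, put
\[\Sigma(X,X'):=\int_0^\infty e^{-t}\,\E'\la DX(\xi),DX'(\xi_t)\ra\,dt.\]
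By Mehler's formula, this is $\la DX,(1+\mathcal L)^{-1}DX'\ra$, where $\mathcal L$ is the Ornstein--Uhlenbeck operator. The following facts hold for any isonormal process; see~\cite[Proposition~4.1]{DO} and the references there.

\begin{prop}\label{prop:mall}
For $2\le p<\infty$,
\begin{gather*}
\|X-\E X\|_p\lesssim\|DX\|_{\Ld^2\Ld^p},\qquad\Cov[X;X']=\E\,\Sigma(X,X'),\\
\dN(X)\lesssim\Var[\Sigma(X,X)]^{1/2}/\Var[X].
\end{gather*}
\end{prop}

For a stationary field $Y$ we have $\|D_zY(x)\|_p=\|D_{z-x}Y(0)\|_p$. The covariance formula therefore gives, for stationary $Y,Y'$,
\begin{equation}\label{eq:cov}
\int|\Cov[Y(x);Y'(0)]|\,dx\lesssim\|DY(0)\|_{\Ld^1\Ld^2}\|DY'(0)\|_{\Ld^1\Ld^2}.
\end{equation}

Let $K:=\nabla(-\nabla\cdot\Aa\nabla)^{-1}\nabla\cdot$. Let $\varphi^s$ and $\sigma^s$ be the correctors and skew-symmetric flux correctors of~\cite[Definition~2.1]{DO}, with $\varphi^0=1$ and $\sigma^0=0$. We suppress tensor indices, write $e$ for a basis vector, and put $\psi^s:=\nabla\varphi^{s+1}+\varphi^se$. For integers $0\le s<\frac d2$,
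\begin{equation}\label{eq:corr}
\nabla\cdot\sigma^{s+1}=\Aa\psi^s-\sigma^se-\E[\Aa\psi^s],\qquad-\triangle\sigma^{s+1}=\nabla\times(\Aa\psi^s-\sigma^se).
\end{equation}

\begin{prop}[{\cite[Theorem~6.1, Corollary~6.2, Proposition~2.2]{DO}}]\label{prop:CZ}
For $1<p,q<\infty$ and $\delta>0$, the following hold, and likewise with $\Aa^*$ in place of $\Aa$.
\begin{enumerate}[(i)]
\item $\|[Kh]_2\|_{\Ld^q\Ld^p}\lesssim\|[h]_2\|_{\Ld^q\Ld^{p+\delta}}$.
\item $\|[\nabla\triangle^{-1}h]_2\|_{\Ld^q\Ld^p}\lesssim\|[h]_2\|_{\Ld^r\Ld^p}$ if $\frac1r=\frac1q+\frac1d<1$.
\item For $s<\frac d2$, the field $\psi^s$ is stationary and $\|[\psi^s]_2(0)\|_p\lesssim1$. Moreover $\|[(\varphi^1,\sigma^1)]_2(x)\|_p\lesssim\la x\ra^{1/2}$.
\end{enumerate}
\end{prop}

We also use three standard facts. First, a multiplier whose symbol has derivatives of order $\alpha$ bounded by $C_\alpha|k|^{-|\alpha|}$ (a Mikhlin multiplier) is bounded on $\Ld^2\Ld^p$ for $1<p<\infty$, cf.~\cite{BCP}. Second,
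\begin{equation}\label{eq:conv}
|h*h'|\le[h]_\infty*[h']_1,\qquad[h*h']_\infty\le[h]_\infty*|h'|.
\end{equation}
Third, a shift of $\xi$ by $\zeta\in\Ld^2$ changes $\Aa$ and $a_0'(G)$ by $O(\|\zeta\|_{\Ld^2})$ in $\Ld^\infty$. Hence the matrix elements of $K$, and of its variants below, between deterministic $\Ld^2$ fields are twice Malliavin differentiable. Their derivatives are computed from $D_z\Aa=a_0'(G)c_0(\cdot-z)$.

\section{Localization of stationary operators}\label{sec:loc}

A random operator is \emph{stationary} if its kernel $A(x,y)$ is stationary under joint translations of $x$ and $y$. Kernels are matrix-valued.

\begin{defin}[Norms at scale $L$]
For $p\ge2$, a random variable $X$, and a stationary operator $A$, let
\begin{gather*}
N_{L,p}(X):=\|X\|_p+\|DX\|_{\Ld^2\Ld^p}+L^{-d/2}\|DX\|_{\Ld^1\Ld^p},\\
N_{L,p}(A):=\int\la\tfrac yL\ra^pN_{L,p}(A(0,y))\,dy,\qquad N'_{L,p}(A):=\int\la\tfrac yL\ra^p\|[A(\cdot,y)]_2(0)\|_p\,dy.
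\end{gather*}
For a family $(A^L)_L$ of stationary operators and numbers $\delta_L>0$, we write
\begin{align*}
A^L=\Oc(\delta_L)&\quad\text{if }N_{L,p}(P_LA^LP_L)\lesssim\delta_L,\\
A^L=\Oc'(\delta_L)&\quad\text{if }N'_{L,p}(A^LP_L)\lesssim\delta_L,\\
A^L\preceq\delta_L&\quad\text{if }\|P_LA^LP_Lh\|_{\Ld^2\Ld^p}\lesssim\delta_L\|h\|_{\Ld^2\Ld^{\tilde p}},\\
A^L\preceq'\delta_L&\quad\text{if }\|[A^LP_Lh]_2\|_{\Ld^2\Ld^p}\lesssim\delta_L\|h\|_{\Ld^2\Ld^{\tilde p}}.
\end{align*}
Each bound is required for all $2\le p<\infty$ and, in the last two lines, for some finite $\tilde p=\tilde p(p)$ and all random $h$.
\end{defin}

By H\"older's and Young's inequalities, $\Oc$ implies $\preceq$ and $\Oc'$ implies $\preceq'$. The norms at scales $L$ and $2L$ are equivalent. The Leibniz rule gives $N_{L,p}(XX')\le N_{L,2p}(X)N_{L,2p}(X')$. With stationarity, this yields
\begin{equation}\label{eq:alg}
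N_{L,p}(AA')\lesssim N_{L,2p}(A)N_{L,2p}(A'),\qquad N'_{L,p}(AA')\lesssim N'_{L,2p}(A)N_{L,2p}(A').
\end{equation}
A multiplier whose symbol, as a function of $Lk$, stays in a bounded subset of $C_c^\infty$ has $N_{L,p}\lesssim1$. In particular $\nabla^\alpha=\Oc(L^{-|\alpha|})$. Conversely, if a fixed constant-coefficient differential operator is $\Oc(L^{-\gamma})$, then its symbol is $O(|k|^\gamma)$ near $0$, so it contains only derivatives of order $\ge\gamma$.

The $\Ld^1$ part of the norm encodes the central limit scaling. For a stationary field $Y$ and a deterministic $g$, Young's inequality gives $\|D\int gY\|_{\Ld^q\Ld^p}\le\|g\|_{\Ld^q}\|DY(0)\|_{\Ld^1\Ld^p}$. Hence, by Proposition~\ref{prop:mall}, for all $l,L$,
\begin{equation}\label{eq:avg}
N_{L,p}\Big(\int g\,(Y-\E Y)\Big)\lesssim\Big(\frac lL\Big)^{\frac d2}\big(\|g\|_{\Ld^1}+L^{\frac d2}\|g\|_{\Ld^2}\big)N_{l,p}(Y(0)).
\end{equation}

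For a kernel $J$, define its moments $J_\alpha(x):=\frac1{\alpha!}\int J(x,x+h)h^\alpha dh$. Let $I(\alpha,s)$ be the set of all scales if $|\alpha|<s$, the set of scales $l<\Lambda$ if $|\alpha|=s$, and the empty set if $|\alpha|>s$.

\begin{lem}[Localization]\label{lem:loc}
Let $\gamma>0$ and $r\ge0$. Let $(A^L)_L$ be stationary operators, and put $A^{1/2}:=0$.
\begin{enumerate}[(i)]
\item Assume $A^L-A^{L/2}=\Oc(L^{-\gamma}\theta_L^r)$. Set $J^l:=P_l(A^l-A^{l/2})P_l$ and
\begin{equation}\label{eq:M}
M^\alpha:=\sum_{l\in I(\alpha,\gamma)}\E J^l_\alpha+\sum_{l\in I(\alpha,\gamma-\frac d2)}(J^l_\alpha-\E J^l_\alpha),\qquad M:=\sum_{|\alpha|\le\gamma}M^\alpha\nabla^\alpha.
\end{equation}
Then $A^L-M=\Oc(L^{-\gamma}\theta_L^{r+1})$. The fields $M^\alpha$ are smooth, and $N_{1,p}(\nabla^\beta M^\alpha(0))\lesssim\theta_1^{r+1}$ for all $\beta$.
\item Assume $A^L-A^{L/2}=\Oc'(L^{-\gamma}\theta_L^r)$. Then $A^L-M=\Oc'(L^{-\gamma}\theta_L^{r+1})$ for a stationary differential operator $M$ of order $\le\gamma$ with $\|[M^\alpha]_2(0)\|_p\lesssim\theta_1^{r+1}$.
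\end{enumerate}
\end{lem}

\subsection{Proof of Lemma~\ref{lem:loc}}
Steps 1 and 2 prove~(i), and Step 3 proves~(ii).

\step1 Contribution of one scale.

Let $\tilde J^l$ stand either for $\E J^l$, in which case we put $s=\gamma$, or for $J^l-\E J^l$, in which case we put $s=\gamma-\frac d2$. Let $n$ be the least nonnegative integer larger than $s$. We claim that
\begin{align}
N_{L,p}\big(P_L\tilde J^l_\alpha\nabla^\alpha P_L\big)&\lesssim L^{-\gamma}(l/L)^{|\alpha|-s}\theta_l^r&&\text{for all }l,L,\label{eq:one}\\
N_{L,p}\Big(P_L\Big(\tilde J^l-\sum_{|\alpha|<n}\tilde J^l_\alpha\nabla^\alpha\Big)P_L\Big)&\lesssim L^{-\gamma}(l/L)^{n-s}\theta_l^r&&\text{for }l\le L.\label{eq:two}
\end{align}
The Taylor remainder $\tau(z,h):=\rho_L(z+h)-\sum_{|\alpha|<n}\frac{h^\alpha}{\alpha!}\nabla^\alpha\rho_L(z)$ satisfies, for every $N$,
\begin{equation}\label{eq:tau}
|\tau(z,h)|\lesssim L^{-d}(|h|/L)^n\la h/L\ra^N\la z/L\ra^{-N}.
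\end{equation}
The kernel at $(0,y)$ of the operator in~\eqref{eq:two} is
\[\iint g_{y,h}(x)\tilde J^l(x,x+h)\,dx\,dh,\qquad g_{y,h}(x):=\rho_L(x)\tau(x-y,h).\]
For $l\le L$ we have
\[\|g_{y,h}\|_{\Ld^1}+L^{d/2}\|g_{y,h}\|_{\Ld^2}\lesssim L^{-d}(l/L)^n\la h/l\ra^{n+N}\la y/L\ra^{-N}.\]
For fixed $h$, the field $x\mapsto\tilde J^l(x,x+h)$ is stationary. In the centered case we apply~\eqref{eq:avg} to it, and in the deterministic case the triangle inequality. In both cases the gain is $(l/L)^{\gamma-s}$. Integrating in $h$ and $y$, with $N>p+d$, gives the bound $(l/L)^{n+\gamma-s}l^{-\gamma}\theta_l^r$. This is~\eqref{eq:two}.

Estimate~\eqref{eq:one} follows in the same way, with the weight $\rho_L(x)\nabla^\alpha\rho_L(x-y)$, from
\begin{equation}\label{eq:mom}
N_{l,p}(J^l_\alpha(0))\lesssim l^{|\alpha|-\gamma}\theta_l^r.
\end{equation}

\step2 Summation.

Since $N_{1,p}\le l^{d/2}N_{l,p}$ on random variables, \eqref{eq:mom} gives $N_{1,p}(\tilde J^l_\alpha(0))\lesssim l^{|\alpha|-s}\theta_l^r$. Note that
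\begin{equation}\label{eq:theta}
\theta_l\le\theta_L(1+|\log_2(l/L)|),\qquad\text{and}\qquad\theta_l\le\theta_L\ \text{ for $l$ between $L$ and $\Lambda$}.
\end{equation}
Taking $L=1$, we see that the sums~\eqref{eq:M} converge, with $N_{1,p}(M^\alpha(0))\lesssim\theta_1^{r+1}$. Each $J^l_\alpha$ has spectrum in $B_4$. Thus $M^\alpha=\rho_{1/4}*M^\alpha$, which gives the bounds on derivatives.

As $P_LP_l=P_L$ for $l<L$, we have $P_LA^LP_L=J^L+\sum_{l<L}P_LJ^lP_L$. The term $J^L$ is bounded by assumption. The mean and the centered part of $\sum_{l<L}J^l-M$ are each of the form
\[\sum_{l<L}\Big(\tilde J^l-\sum_{|\alpha|<n}\tilde J^l_\alpha\nabla^\alpha\Big)-\sum_{|\alpha|<s}\sum_{l\ge L}\tilde J^l_\alpha\nabla^\alpha+\sum_{|\alpha|=s}\Big(\sum_{l<L}-\sum_{l<\Lambda}\Big)\tilde J^l_\alpha\nabla^\alpha.\]
By Step 1 and~\eqref{eq:theta}, the first two sums converge geometrically and are $\Oc(L^{-\gamma}\theta_L^r)$. The third involves fewer than $\theta_L$ scales, each of which contributes $\Oc(L^{-\gamma}\theta_L^r)$.

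\step3 The one-sided version.

Set $J^l:=(A^l-A^{l/2})P_l$ and $M^\alpha:=\sum_{l\in I(\alpha,\gamma)}J^l_\alpha$, and take $s=\gamma$. The kernel of $(J^l-\sum_{|\alpha|<n}J^l_\alpha\nabla^\alpha)P_L$ is $\int J^l(x,x')\tau(x-y,x'-x)\,dx'$. For $|x|\le1$ we have $|x'-x|\lesssim l\la x'/l\ra$. Hence~\eqref{eq:tau} and the triangle inequality bound the $N'_{L,p}$ norm of this operator by $(l/L)^nl^{-\gamma}\theta_l^r$ for $l\le L$. Likewise $\|[J^l_\alpha]_2(0)\|_p\lesssim l^{|\alpha|-\gamma}\theta_l^r$. These bounds give the one-sided analogues of~\eqref{eq:two} and~\eqref{eq:one}, and the summation is as in Step 2.\qed

\section{Commutators at finite scales}\label{sec:flow}

From now on we work with $\e=1$, and a subscript $\e$ indicates rescaling. For an admissible pair, let $\bar A$ be the multiplier with symbol
\[\bar A(k):=\bar\Aa+\chi(L_0k/2)\,(\Ac(ik)-\bar\Aa).\]
It satisfies $\operatorname{Re}k\cdot\bar A(k)k\ge\frac\lambda2|k|^2$. We screen large scales by the mass term $\mu_L:=L^{-2}P_{4L}$, which acts only on low frequencies, and we put $\mu_\infty:=0$.

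\begin{defin}[Screened operators]
For $L\le\infty$, with $b:=\Aa-\bar A$, let
\begin{gather*}
K^L:=\nabla(\mu_L-\nabla\cdot\Aa\nabla)^{-1}\nabla\cdot,\qquad\bar K^L:=\nabla(\mu_L-\nabla\cdot\bar A\nabla)^{-1}\nabla\cdot,\\
W^L:=1+K^Lb,\qquad T^L:=bW^L.
\end{gather*}
We also write $\bar K:=\bar K^\infty$, $V^L:=\bar K-\bar K^L$, and $Q^L:=\bar K^L-\bar K^{L/2}$ for $L\ge2$.
\end{defin}

By the Lax--Milgram lemma, these operators are bounded on $\Ld^2(\R^d)^d$, uniformly in the realization. The resolvent identity gives
\begin{equation}\label{eq:res}
K^Lb=\bar K^LT^L,\qquad bK^L=T^L\bar K^L,\qquad K^L=W^L\bar K^L=\bar K^L+\bar K^LT^L\bar K^L.
\end{equation}
Thus $W^\infty$ maps the homogenized field $\bar Kf$ to the true field $Kf$, and $T^\infty$ maps it to the commutator $(\Aa-\bar A)Kf$.

By~\eqref{eq:res}, $T^L=b+b\bar K^LT^L=b+T^L\bar K^Lb$. Therefore
\[T^L\bar K^{L'}T^{L'}=(1+T^L\bar K^L)(T^{L'}-b)=T^{L'}-T^L+T^L\bar K^LT^{L'}.\]
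Together with $W^L=1+\bar K^LT^L$, this gives the flow identities
\begin{equation}\label{eq:flow}
T^{L'}-T^L=T^L(\bar K^{L'}-\bar K^L)T^{L'},\qquad W^{L'}-W^L=W^L(\bar K^{L'}-\bar K^L)T^{L'}.
\end{equation}

In the variable $k'=Lk$, the symbol of $\bar K^L$ is $-k'\otimes k'/(k'\cdot\bar A(k'/L)k'+\chi(4k'))$. It is smooth, uniformly in $L<\infty$. The symbols of $Q^L$ and $V^L$ vanish for $|k|\ge1/L$. Hence $Q^L=P_{L/2}Q^LP_L$ with $N_{L,p}(Q^L)\lesssim1$, and $V^L=P_LV^LP_L$ is a Mikhlin multiplier, uniformly in $L$. With~\eqref{eq:alg}, we obtain the product rules
\begin{align}
A^L=\Oc(\delta_L),\quad\tilde A^L=\Oc(\tilde\delta_L)\quad&\Longrightarrow\quad A^{L/2}Q^L\tilde A^L=\Oc(\delta_{L/2}\tilde\delta_L),\label{eq:pQ}\\
A^L\preceq\delta_L,\quad\tilde A^L\preceq\tilde\delta_L\quad&\Longrightarrow\quad A^LV^L\tilde A^L\preceq\delta_L\tilde\delta_L.\label{eq:pV}
\end{align}
Both remain true if the bounds on $A^L$ and on the product are primed.

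The next result contains all the PDE input for the expansions.

\begin{prop}[Size of the screened commutators]\label{prop:T}
There is an admissible pair for which
\[T^L=\Oc(L^{-\frac d2}),\qquad\E T^L=\Oc(L^{-\frac{d+1}2}),\qquad W^L=\Oc'(1),\qquad T^\infty\preceq L^{-\frac d2}.\]
\end{prop}

\subsection{Proof of Proposition~\ref{prop:T}}
In Steps 1--3 the admissible pair is arbitrary. We write $\omega:=\la(\cdot-y)/L\ra$.

\step1 Proof that the solution $w\in H^1$ of $(\mu_L-\nabla\cdot\Aa\nabla)w=\nabla\cdot h$ satisfies, for all $N$,
\begin{equation}\label{eq:weight}
L^{-1}\|\omega^Nw\|_{\Ld^2}+\|\omega^N\nabla w\|_{\Ld^2}\lesssim\|\omega^Nh\|_{\Ld^2}.
\end{equation}
This is deterministic, so by scaling we may take $L=1$ and $y=0$. For $\delta\le1$, the bounded weight $\varpi(x)=\min(\la\delta x\ra,R)^N$ satisfies $|\nabla\varpi|\lesssim\delta\varpi$ and $|\varpi(x)/\varpi(x')-1|\lesssim\delta\la x-x'\ra^{N+1}$. Thus $\varpi P_4\varpi^{-1}-P_4$ has norm $\lesssim\delta$ on $\Ld^2$. Testing the equation with $\varpi^2w$, we find for $\tilde w=\varpi w$,
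\[\la\tilde w,P_4\tilde w\ra+\lambda\|\nabla\tilde w\|_{\Ld^2}^2\lesssim\delta\|\tilde w\|_{H^1}^2+\|\varpi h\|_{\Ld^2}\|\tilde w\|_{H^1}.\]
The left-hand side controls $\|\tilde w\|_{H^1}^2$. Choose $\delta$ small and let $R\uparrow\infty$.

\step2 Proof that $H_y:=W^L(\rho_L(\cdot-y)e)$ satisfies, for all $N$ and $2\le p,q<\infty$,
\begin{equation}\label{eq:H}
\|\omega^N[H_y]_2\|_{\Ld^q\Ld^p}\lesssim L^{-d+d/q}.
\end{equation}
Write $H_y=F+\nabla w$, where $F=\rho_L(\cdot-y)e$ and $w$ is as in Step 1 with $h=bF$. Since $|h|\lesssim L^{-d}\omega^{-N}$ for all $N$, \eqref{eq:weight} gives the deterministic bounds
\begin{equation}\label{eq:Hdet}
\|\omega^NH_y\|_{\Ld^2}\lesssim L^{-d/2},\qquad|\mu_Lw|\lesssim L^{-d-1}\omega^{-N}.
\end{equation}
Integrating the equation shows that $\int\mu_Lw=0$. Therefore $h':=-\nabla\triangle^{-1}\mu_Lw$ satisfies $|h'|\lesssim L^{-d}\omega^{-d}$. As $\nabla w=K(h+h')$, Proposition~\ref{prop:CZ}(i) yields~\eqref{eq:H} for $N=0$.

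For general $N$, take a small $\vartheta>0$ and write
\[\omega^N[H_y]_2=(\omega^{N/\vartheta}[H_y]_2)^\vartheta\,[H_y]_2^{1-\vartheta}.\]
Apply H\"older's inequality in both variables, using~\eqref{eq:Hdet} in $\Ld^2\Ld^2$ for the first factor and the case $N=0$ for the second. This proves~\eqref{eq:H}.

The kernel of $W^LP_L$ has the columns $H_y(x)$. So~\eqref{eq:H} with $q=2$, stationarity, and the Cauchy--Schwarz inequality give $W^L=\Oc'(1)$.

\step3 Proof that $T^L-\E T^L=\Oc(L^{-d/2})$.

From $DK^L=K^L(D\Aa)K^L$ we get $DT^L=(1+bK^L)(D\Aa)W^L$. Let $X$ be an entry of $(P_LT^LP_L)(0,y)$, and let $H^*_0$ be the analogue of $H_0$ for the adjoint operators. By~\eqref{eq:conv},
\[|DX|\lesssim[c_0]_\infty*\big([H_0^*]_2[H_y]_2\big).\]
By~\eqref{eq:c0}, and by~\eqref{eq:H} with $q=4$ and $q=2$,
\[\|DX\|_{\Ld^2\Ld^p}+L^{-d/2}\|DX\|_{\Ld^1\Ld^p}\lesssim L^{-3d/2}\la y/L\ra^{-N}.\]
Apply Proposition~\ref{prop:mall} and integrate in $y$.

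\step4 Proof that $\E T^L=\Oc(L^{-1/4})$ if $\bar A=\bar\Aa$.

Let $\varphi,\sigma$ be the first-order corrector and flux corrector of $\Aa^*$ in a direction $e'$, so that $(\Aa^*-\bar\Aa^*)e'=\nabla\cdot\sigma-\Aa^*\nabla\varphi$. In the notation of Step 2, $\nabla\cdot\Aa H_y=\mu_Lw+\nabla\cdot\bar\Aa F$. Integration by parts and the skew-symmetry of $\sigma$ show that $X=\int\rho_L\,e'\cdot(\Aa-\bar\Aa)H_y$ equals
\[\int\varphi\big(\nabla\rho_L\cdot\Aa H_y+\rho_L(\mu_Lw+\nabla\cdot\bar\Aa F)\big)-\sum_{i,j}\int\sigma_{ij}\big((H_y)_i\nabla_j\rho_L+\rho_L\nabla_jF_i\big).\]
Proposition~\ref{prop:CZ}(iii) and~\eqref{eq:Hdet} give $\E|X|\lesssim L^{-d-1/2}$. Also $|X|\lesssim L^{-d}\la y/L\ra^{-N}$, by~\eqref{eq:Hdet}. Take the geometric mean of these two bounds.

\step5 Choice of the admissible pair.

Assume that $\E T^L=\Oc(L^{-\gamma})$ for some admissible pair and some $0<\gamma\le\frac d2$. We construct another pair for which this holds with $\tilde\gamma:=\min(\frac32\gamma,\frac{d+1}2)$.

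By Step 3, $T^L=\Oc(L^{-\gamma})$. By~\eqref{eq:flow} and~\eqref{eq:pQ}, its increments are $\Oc(L^{-2\gamma})$. Apply Lemma~\ref{lem:loc}(i) to $\E T^L$ with $\Lambda=1$, and discard the derivatives of order $\ge\tilde\gamma$. This gives a real matrix polynomial $\mathcal P$ of degree $<\tilde\gamma$, hence $\le\frac d2$, such that
\[\E T^L-\mathcal P(\nabla)=\Oc(L^{-\tilde\gamma}).\]
As $\mathcal P(\nabla)=\Oc(L^{-\gamma})$, its monomials have degree $\ge\gamma$.

Replace $\Ac$ by $\Ac+\mathcal P$, and increase $L_0$ so that the pair is admissible. This adds to $\bar A$ a multiplier $\pi$ whose symbol lies in $C_c^\infty$ and equals $\mathcal P(ik)$ near $0$. The operator $K^L$ is unchanged. By~\eqref{eq:res}, the new commutator is
\[T^L-\pi-\pi\bar K^LT^L-T^L\bar K^L\pi+\pi(\bar K^L+\bar K^LT^L\bar K^L)\pi.\]
The multipliers $L^\gamma P_{L/2}\pi$ and $P_{L/2}\bar K^L$ have $N_{L,p}\lesssim1$. So the last three terms are $\Oc(L^{-2\gamma})$, and the expectation of the whole expression is $\Oc(L^{-\tilde\gamma})$.

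Start from Step 4 and repeat this with $\gamma$ replaced by $\min(\tilde\gamma,\frac d2)$. After finitely many rounds $\gamma=\frac d2$, and then $\tilde\gamma=\frac{d+1}2$ because $d\ge2$. We fix the resulting pair for the rest of the article. By Step 3, $T^L=\Oc(L^{-d/2})$.

\step6 Conclusion.

Proposition~\ref{prop:CZ}(i) and~\eqref{eq:conv} give $T^\infty=b+bKb\preceq1$. By~\eqref{eq:flow} and~\eqref{eq:pV}, we deduce $T^\infty=T^L+T^LV^LT^\infty\preceq L^{-d/2}$.\qed

\section{Proof of the pathwise expansions}\label{sec:path}

We compare the true operators with formal power series that obey the same flow. Let
\[\Pi:=P_{L_0}\bar K,\qquad\Pi^L:=\bar K^L-(1-P_{L_0})\bar K.\]
Then $\Pi^\infty=\Pi$ and $\Pi^{L'}-\Pi^L=\bar K^{L'}-\bar K^L$. For $L<\infty$ the symbol of $\Pi^L$ lies in $C_c^\infty$. Given $M(t)=\sum_{j\ge1}t^jM_j$ and $E(t)=\sum_{j\ge0}t^jE_j$, define $T_j^L$ and $W_j^L$ as the coefficients of $t^j$ in
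\[T^L(t):=\sum_{r\ge0}M(t)(\Pi^LM(t))^r,\qquad W^L(t):=E(t)(1+\Pi^LT^L(t)).\]
For instance, $T_1^L=M_1$ and $T_2^L=M_2+M_1\Pi^LM_1$. The $M_j$ will have coefficients as in Lemma~\ref{lem:loc}(i). So $M_j$ and $\Pi^L$ preserve the space of fields whose derivatives of all orders lie in every $\Ld^2\Ld^p$, $2\le p<\infty$, and the compositions are well defined there. Since $\bar A(k)=\Ac(ik)$ for $|k|\le2/L_0$, the solution of~\eqref{eq:hier} is
\begin{equation}\label{eq:U}
\nabla U^0_\e=\Pi_\e f,\qquad\nabla U^j_\e=\Pi_\e T^\infty_{j,\e}\Pi_\e f.
\end{equation}

Define the remainders
\[R_m^L:=T^L-\sum_{j=1}^mT_j^L,\qquad S_m^L:=W^L-\sum_{j=0}^mW_j^L,\]
so that $R_0^L=T^L$ and $S_{-1}^L=W^L$. The proof of~\eqref{eq:flow} applies to $T^L(t)$ and $W^L(t)$, with $M(t)$ and $\Pi^L$ in place of $b$ and $\bar K^L$. Subtracting the two versions of~\eqref{eq:flow} and writing $Q=\bar K^{L'}-\bar K^L$, we obtain
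\begin{align}
R_m^{L'}-R_m^L&=R_{m-1}^LQT^{L'}+\sum_{i=1}^{m-1}T_i^LQR_{m-i}^{L'}&&(m\ge1),\label{eq:R}\\
S_m^{L'}-S_m^L&=S_{m-1}^LQT^{L'}+\sum_{i=0}^{m-1}W_i^LQR_{m-i}^{L'}&&(m\ge0).\label{eq:S}
\end{align}
The right-hand side of~\eqref{eq:R} does not involve $M_m$, and that of~\eqref{eq:S} does not involve $E_m$. This allows an inductive construction.

\begin{prop}\label{prop:main}
One can choose $M_j$ and $E_j$ of order $\le(j+1)\frac d2$, with $N_{1,p}(\nabla^\beta M_j^\alpha(0))\lesssim\theta_1^{2j-1}$ and $\|[E_j^\alpha]_2(0)\|_p\lesssim\theta_1^{2j+1}$, such that for all $m\ge0$,
\[R_m^L=\Oc\big(L^{-(m+1)\frac d2}\theta_L^{(2m-1)_+}\big),\qquad S_m^L=\Oc'\big(L^{-(m+1)\frac d2}\theta_L^{2m+1}\big).\]
The same bounds hold for $R_m^\infty$ and $S_m^\infty$ in the sense of $\preceq$ and $\preceq'$, respectively. In particular, since $T_j=R_{j-1}-R_j$,
\begin{equation}\label{eq:Tj}
T_j^L=\Oc\big(L^{-j\frac d2}\theta_L^{2j-1}\big),\qquad T_j^\infty\preceq L^{-j\frac d2}\theta_L^{2j-1}.
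\end{equation}
\end{prop}

\begin{proof}
Let $\gamma=(m+1)\frac d2$.

\step1 Construction of $M_m$.

The bound on $R_0^L$ is Proposition~\ref{prop:T}. Let $m\ge1$ and assume that $M_1,\dots,M_{m-1}$ have been constructed. They determine $A^L:=R_m^L+M_m$. By~\eqref{eq:R}, \eqref{eq:pQ}, and the induction hypothesis, we have for $L\ge2$,
\[A^L-A^{L/2}=\Oc(L^{-\gamma}\theta_L^{2m-2}).\]
Indeed, the powers of $L^{-d/2}$ add up to $m+1$ in each product, and those of $\theta_L$ add up to at most $2m-2$.

For $L=1$, the operator $A^1$ is $R^1_{m-1}$ minus the sum of the chains $M_{j_1}\Pi^1\cdots\Pi^1M_{j_r}$ with $r\ge2$ and $j_1+\dots+j_r=m$. Both $M_j\Pi^1$ and $M_jP_1$ have $N_{1,p}\lesssim\theta_1^{2j-1}$. Hence~\eqref{eq:alg} gives $N_{1,p}(P_1A^1P_1)\lesssim\theta_1^{2m-2}$. Lemma~\ref{lem:loc}(i) now provides $M_m$ with the required properties.

\step2 Construction of $E_m$.

Start from $S_{-1}^L=\Oc'(1)$, assume that $E_0,\dots,E_{m-1}$ have been constructed, and let $A^L:=S_m^L+E_m$. For $i<m$ we have $W_i^L=S_{i-1}^L-S_i^L=\Oc'(L^{-id/2}\theta_L^{2i+1})$. By~\eqref{eq:S} and Step 1, for $L\ge2$,
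\[A^L-A^{L/2}=\Oc'(L^{-\gamma}\theta_L^{2m}).\]
The initial term $A^1=S^1_{m-1}-\sum_{i<m}E_i\Pi^1T^1_{m-i}$ obeys the same bound, by~\eqref{eq:alg}. Lemma~\ref{lem:loc}(ii) provides $E_m$.

\step3 Removal of the screening.

Use~\eqref{eq:R} and~\eqref{eq:S} with $L'=\infty$, so that $Q=V^L$. Starting from $T^\infty\preceq L^{-d/2}$, rule~\eqref{eq:pV} gives the bound on $R_m^\infty$ by induction on $m$, with the same count of powers as above. It then gives the bound on $S_m^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(i)--(ii)]
Let $\gamma=(m+1)\frac d2=s-1$. Let $F,F'$ be deterministic with spectrum in $\{|k|\le1/\e\}$. Decompose $F=\sum_{n\ge0}F_n$ by restricting its Fourier transform to $|k|\le1$ for $n=0$, and to $2^{n-1}<|k|\le2^n$ for $n\ge1$. Do the same for $F'$.

For nonzero pieces $F_n,F'_{n'}$, let $N=\max(n,n')$. There is a scale $L\simeq(\e2^N)^{-1}$ such that $P_{\e L}$ fixes both pieces, and $\theta_L\lesssim(1+N)\theta_{1/\e}$. After rescaling, Proposition~\ref{prop:main} gives
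\[\|\la F'_{n'},R^\infty_{m,\e}F_n\ra\|_p\lesssim(\e2^N)^\gamma\big((1+N)\theta_{1/\e}\big)^{(2m-1)_+}\|F_n\|_{\Ld^2}\|F'_{n'}\|_{\Ld^2}.\]
Here we used that the norm of $\Ld^2\Ld^p$ dominates that of $\Ld^p(\Omega;\Ld^2)$. Summing over $n,n'$, and arguing in the same way for $S_m^\infty$, we obtain
\begin{align}
\|\la F',R^\infty_{m,\e}F\ra\|_p&\lesssim\e^\gamma\theta_{1/\e}^{(2m-1)_+}\|F\|_{H^s}\|F'\|_{H^s},\label{eq:bil}\\
\|S^\infty_{m,\e}F\|_{\Ld^p(\Omega;\Ld^2)}&\lesssim\e^\gamma\theta_{1/\e}^{2m+1}\|F\|_{H^s}.\label{eq:lin}
\end{align}
Write $P=P_{\e L_0}$. By~\eqref{eq:res} and~\eqref{eq:U},
\begin{align*}
\la Pg,K_\e Pf\ra-\la Pg,\nabla U^0_\e\ra-\sum_{j=1}^m\la g,\nabla U^j_\e\ra&=\la\Pi_\e^*g,R^\infty_{m,\e}\Pi_\e f\ra,\\
K_\e Pf-\sum_{i+j\le m}E_{i,\e}\nabla U^j_\e&=S^\infty_{m,\e}\Pi_\e f.
\end{align*}
The right-hand sides are estimated by~\eqref{eq:bil} and~\eqref{eq:lin}. On the left, the factors $P$ can be removed, because $K_\e$ and $\Pi_\e$ are bounded on $\Ld^2$ and $\|(1-P)f\|_{\Ld^2}\lesssim\e^s\|f\|_{H^s}$. Since $\nabla u_\e=K_\e f$, both claims follow.
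\end{proof}

\section{Proof of the scaling limits}\label{sec:lim}

\begin{proof}[Proof of Theorem~\ref{th:main}(iii)]
The bounds on the coefficients are part of Proposition~\ref{prop:main}. The operator $M_1$ is given by~\eqref{eq:M} with $A^L=T^L$ and $\gamma=d$, so $Y=M_1^0$ does not depend on $\Lambda$. For $\Lambda=1$ we have $\E M_1=\E T^L-\E R_1^L=\Oc(L^{-(d+1)/2})$. Hence
\begin{equation}\label{eq:mean}
\E M_1^\alpha=0\qquad\text{for }|\alpha|\le\tfrac d2,
\end{equation}
and in particular $\E Y=0$.

It remains to prove a central limit theorem for a centered, vector-valued, quasi-local field $Z$. Let $\mathcal F_R$ be generated by $\xi|_{B_R}$, and let $Z^R$ be the stationary field with $Z^R(0)=\E[Z(0)|\mathcal F_R]$. Then $D_zZ^R(0)=\mathbf 1_{B_R}(z)\E[D_zZ(0)|\mathcal F_R]$. Martingale and dominated convergence give $\|D(Z-Z^R)(0)\|_{\Ld^1\Ld^2}\to0$. By~\eqref{eq:cov}, for $g\in\Ld^2$,
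\[\sup_\e\Big\|\e^{-d/2}\int g\,(Z-Z^R)(\tfrac\cdot\e)\Big\|_2\lesssim\|g\|_{\Ld^2}\|D(Z-Z^R)(0)\|_{\Ld^1\Ld^2}\xrightarrow{R\uparrow\infty}0.\]
The field $Z^R$ has finite range of dependence and moments of all orders, so the classical central limit theorem applies to it. Letting $R\uparrow\infty$, we conclude that $\e^{-d/2}Z(\frac\cdot\e)$, tested with finitely many $\Ld^2$ functions, converges in law to the white noise with covariance $\int\Cov[Z(x);Z(0)]\,dx$.
\end{proof}

We record an elementary fact. The symbol of $\bar K_0$ is $\widehat K_0(k)=-k\otimes k/(k\cdot\bar\Aa k)$, and
\begin{equation}\label{eq:nonconst}
k\mapsto v\cdot\widehat K_0(k)v'\quad\text{is not constant if }v,v'\ne0.
\end{equation}
Indeed, it is not identically zero, but it vanishes for $k\perp v$, and $d\ge2$.

\begin{proof}[Proof of Corollary~\ref{cor}]
Comparing symbols gives $\Pi_\e f=\nabla\bar u+O(\e)$ and $\Pi_\e^*g=\nabla\bar v+O(\e)$ in every $H^s$. By Theorem~\ref{th:main}(i) with $m=1$, the first quantity in the statement is
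\[\e^{-d/2}\la\Pi_\e^*g,M_{1,\e}\Pi_\e f\ra+o(1)\qquad\text{in }\Ld^2(\Omega).\]
By~\eqref{eq:cov} and~\eqref{eq:mean}, the terms of $M_1$ with $\alpha\ne0$ tend to zero. The first claim then follows from Theorem~\ref{th:main}(iii).

By Theorem~\ref{th:main}(i) with $m=2$, the second quantity is $\e^{-d}\la\Pi_\e^*g,T^\infty_{2,\e}\Pi_\e f\ra+o(1)$. Since $T_2=R_1-R_2$, estimate~\eqref{eq:bil} allows us to replace the two test fields by $P_{\e L_0}\nabla\bar v$ and $P_{\e L_0}\nabla\bar u$, at the cost $O(\e|\log\e|^3)$. Removing $P_{\e L_0}$ costs less than any power of $\e$, because $T^\infty_{2,\e}:H^{2d}\to\Ld^2\Ld^2$ is uniformly bounded. As the supports are disjoint, the differential operator $M_{2,\e}$ now drops out. We are left with
\[\big\la\e^{-d/2}M_{1,\e}^*\nabla\bar v,\ \Pi_\e\,\e^{-d/2}M_{1,\e}\nabla\bar u\big\ra.\]
By~\eqref{eq:cov}, the rescaled centered coefficients of $M_1$ are bounded in $\Ld^2(\Omega;H^{-d}_{\rm loc})$, which gives tightness. With~\eqref{eq:mean}, the pair $\e^{-d/2}(M_{1,\e}^*\nabla\bar v,M_{1,\e}\nabla\bar u)$ therefore converges in law to $(\Gamma^*\nabla\bar v,\Gamma\nabla\bar u)$ in $H^{-N}$, for $N$ large. The symbols of $\Pi_\e$ satisfy uniform Mikhlin bounds and converge pointwise to $\widehat K_0$. So their kernels converge to $\bar K_0$ in $C^\infty_{\rm loc}(\R^d\setminus\{0\})$. The supports being disjoint, the continuous mapping theorem gives the second claim.

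Finally, write $\Gamma=\sum_r\mathsf B_r\,w_r$ with nonzero matrices $\mathsf B_r$ and independent scalar white noises $w_r$. The variance of the limit is at least
\[\iint|\nabla\bar v(x)\cdot\mathsf B_1\bar K_0(x-y)\mathsf B_1\nabla\bar u(y)|^2\,dx\,dy.\]
By~\eqref{eq:nonconst}, $\mathsf B_1\bar K_0(z)\mathsf B_1\ne0$ for some $z\ne0$. Choose $\bar u,\bar v\in C_c^\infty$ with disjoint supports and suitable gradients at $0$ and $z$, and take $f=-\bar\Aa\nabla\bar u$ and $g=-\bar\Aa^*\nabla\bar v$.
\end{proof}

\section{Proof of the optimality result}\label{sec:opt}

The idea is that a distant fluctuation acts on $T_j$ like an external field applied to $T_{j-1}$. This dependence passes through $\bar K$, whose symbol is discontinuous at the origin, so no quasi-local term can cancel it. Consequently, if $T_j$ is abnormally small, so is $T_{j-1}$.

\begin{proof}[Proof of Theorem~\ref{th:main}(iv)]
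Let $n=m+1$ and $\e=1/\Lambda$. Assume, for a contradiction, that the variance in~(iv) is $o(\e^{nd})$ for all $f,g\in C_c^\infty$. We consider scales $L\ge\Lambda$ and write $\eta:=\Lambda/L$, so that $\theta_L=1+|\log_2\eta|$. We also write $F_{(R)}:=R^{-d/2}F(\cdot/R)$ for scales $R$.

A \emph{test family} is a family of scalar stationary fields $\Psi$, indexed by $\Lambda$, with $\sup_\Lambda N_{\Lambda,p}(\Psi(0))<\infty$ for all $p$. Test families form an algebra containing the constants. Below, implicit constants may depend on the test family and on fixed test functions.

\step1 Response coefficients.

Let $\mathcal G:=\Lambda\nabla\cdot P_{2\Lambda}$, which maps vector fields to scalar fields. For a test family $\Psi$, set
\[\tilde T_j^L:=\Lambda^{jd/2}T_j^L,\qquad Z_j^L:=\Psi\mathcal G\tilde T_j^L.\]
We claim that there are deterministic row vectors $\beta_j=\beta_j[\Psi]$, bounded in $\Lambda$, with
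\begin{equation}\label{eq:beta}
Z_j^L-\beta_j=\Oc(\eta^{1/2}),\qquad Z_j^\infty-\beta_j\preceq\eta^{1/2}.
\end{equation}
By~\eqref{eq:Tj}, $\tilde T_j^L=\Oc(\eta^{jd/2}\theta_L^{2j-1})$. As $\mathcal G=\mathcal GP_\Lambda$, this gives $Z_j^\Lambda=\Oc(1)$ at $L=\Lambda$. The flow identity for $T^L(t)$ yields
\begin{equation}\label{eq:Z}
Z_j^{L'}-Z_j^L=\sum_{i=1}^{j-1}Z_i^L(\bar K^{L'}-\bar K^L)\tilde T_{j-i}^{L'}.
\end{equation}
If~\eqref{eq:beta} holds for all $i<j$, then $Z_j^L-Z_j^{L/2}=\Oc(\eta^{3/4})$ for $L>\Lambda$, and $Z_j^\infty-Z_j^L\preceq\eta^{3/4}$. Apply Lemma~\ref{lem:loc}(i) with $\gamma=\frac34$ to $\Lambda^{-\gamma}Z_j^L$, extended by zero for $L<\Lambda$. For this $\gamma$, the operator~\eqref{eq:M} is a deterministic constant. Multiplied by $\Lambda^\gamma$, it is bounded by $C\sum_{l\ge\Lambda}(\Lambda/l)^{3/4}\lesssim1$. This proves the claim by induction.

For Schwartz functions $\phi$ and vector fields $F$ with spectrum in $B_1$, \eqref{eq:beta} implies
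\begin{equation}\label{eq:beta2}
\Big|\E\la\phi_{(R)},Z_j^\infty F_{(R)}\ra-\beta_j[\Psi]\int\phi F\Big|\lesssim(\Lambda/R)^{1/2}\qquad(R\ge\Lambda).
\end{equation}
Letting $R\uparrow\infty$ shows that $\beta_j$ is linear in $\Psi$. Let $(\mathrm H_j)$ be the statement that $\beta_j[\Psi]\to0$ as $\Lambda\uparrow\infty$ for every centered test family $\Psi$.

\step2 Proof of $(\mathrm H_n)$.

By our assumption and Theorem~\ref{th:main}(i), the variance of $\e^{-nd/2}\la g,\nabla U^n_\e\ra$ tends to zero for $f,g\in C_c^\infty$. By the same item, this bilinear form is bounded from $H^s\times H^s$ to $\Ld^2(\Omega)$, uniformly in $\e$, for $s$ large. The convergence therefore extends to families $f_\e,g_\e$ that converge in $H^s$.

Given Schwartz gradient fields $F,F'$ with compact spectrum, take $f_\e=-\Ac(\e\nabla)F$ and $g_\e=-\Ac(\e\nabla)^*F'$. For small $\e$ we have $\Pi_\e f_\e=F$ and $\Pi_\e^*g_\e=F'$. Thus
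\begin{equation}\label{eq:small}
\Var\big[\la F'_{(\Lambda)},\tilde T_n^\infty F_{(\Lambda)}\ra\big]\to0,
\end{equation}
and this variance is bounded uniformly over translates of $F'$.

Now $(\mathcal Gh)(\Lambda x)=-\Lambda^{-d/2}\la(\nabla\rho_2(\cdot-x))_{(\Lambda)},h\ra$. Fix $\eta$ and a gradient field $F$ as in~\eqref{eq:beta2}. For centered $\Psi$,
\[|\E\la\phi_{(L)},Z_n^\infty F_{(L)}\ra|\le\|\Psi\|_2\int|\phi_{(1/\eta)}(x)|\Var\big[\la(\nabla\rho_2(\cdot-x))_{(\Lambda)},\tilde T_n^\infty F_{(L)}\ra\big]^{\frac12}dx.\]
This tends to zero by~\eqref{eq:small}, applied to $F_{(1/\eta)}$, and dominated convergence. Hence~\eqref{eq:beta2} gives $\limsup_\Lambda|\beta_n[\Psi]\int\phi F|\lesssim\eta^{1/2}$. Choose $F=\nabla\rho_2$ and $\phi=e\cdot\nabla\rho_2$, so that $\int\phi F$ is a positive multiple of $e$, and let $\eta\downarrow0$.

\step3 Proof that $(\mathrm H_j)$ implies $(\mathrm H_{j-1})$ for $j\ge2$.

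Fix a centered test family $\Psi$, and set $A^L:=Z_j^L-\beta_{j-1}\bar K^L\Lambda^{d/2}M_1$. At $L=\Lambda$ it is $\Oc(1)$. Its increments are given by~\eqref{eq:Z}, with $Z_{j-1}^L$ replaced by $Z_{j-1}^L-\beta_{j-1}$. By~\eqref{eq:beta}, they are $\Oc(\eta^{d/2+1/3})$, and likewise $A^\infty-A^L\preceq\eta^{d/2+1/3}$. Apply Lemma~\ref{lem:loc}(i) as in Step 1, now with $\gamma=\frac d2+\frac13$. We obtain
\begin{equation}\label{eq:ope}
Z_j^\infty-\beta_{j-1}\bar K\Lambda^{d/2}M_1-\Theta-\mathcal P(\nabla)\preceq\eta^{\frac d2+\frac14}.
\end{equation}
Here $\mathcal P$ is a deterministic polynomial and $\Theta$ is a centered stationary field; neither depends on $L$. By~\eqref{eq:M} and~\eqref{eq:mom},
\begin{equation}\label{eq:Theta}
\|D\Theta(0)\|_{\Ld^1\Ld^2}\lesssim\sum_{l\ge\Lambda}l^{d/2}(\Lambda/l)^{\frac d2+\frac13}\lesssim\Lambda^{d/2}.
\end{equation}

Since $\Gamma\ne0$, the matrix $Y$ has an entry $Y'$ such that $\mathsf C(x):=\E[Y'(x)Y(0)]$ has nonzero integral $\mathsf B$. Let $\zeta$ be real and even, with $\hat\zeta\in C_c^\infty(B_{1/2}\setminus\{0\})$ and $\zeta(0)=0$. Define
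\[\Phi:=\Lambda^{-d/2}\zeta(\cdot/L)*Y'.\]
By~\eqref{eq:avg}, $\|\Phi\|_2\lesssim\eta^{-d/2}$, and $\Phi$ is a centered test family for each fixed $\eta$.

Let $\phi$ be as in~\eqref{eq:beta2}, with $\int\phi^2=1$. For $R$ large, the spectrum of $\Phi\phi_{(R)}$ lies in a fixed compact subset of $B_{1/L}\setminus\{0\}$. Apply~\eqref{eq:ope} to $\phi_{(R)}e$, pair with $\Phi\phi_{(R)}$, take the expectation, and let $R\uparrow\infty$. The terms behave as follows.
\begin{enumerate}[$\bullet$]
\item The first tends to $\beta_j[\Phi\Psi]e$, by~\eqref{eq:beta2}.
\item In the second, $\bar K$ may be replaced by convolution with a Schwartz function, because of the location of the spectrum. The terms of $M_1$ with $\alpha\ne0$ carry a factor $R^{-|\alpha|}$, so only $Y$ contributes to the limit.
\item The third equals $\E[\Phi\Theta]e$, and the fourth vanishes since $\E\Phi=0$.
\end{enumerate}
Writing $\bar K[\zeta(\cdot/L)]$ for the matrix field obtained by applying each entry of $\bar K$, we arrive at
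\begin{equation}\label{eq:key}
\Big|\beta_j[\Phi\Psi]-\beta_{j-1}[\Psi]\int\bar K[\zeta(\cdot/L)]\,\mathsf C-\E[\Phi\Theta]\Big|\lesssim\eta^{1/4}.
\end{equation}

Let $\Lambda\uparrow\infty$ at fixed $\eta$. By dominated convergence, the integral tends to $(\bar K_0\zeta)(0)\mathsf B$. By $(\mathrm H_j)$, we have $\beta_j[\Phi\Psi]=\beta_j[1]\,\E[\Phi\Psi]+o(1)$. With $\Theta':=\Theta-\beta_j[1]\Psi$, we can write
\[\E[\Phi\Theta']=\int\zeta(\eta x)\,\nu_\Lambda(dx),\qquad\nu_\Lambda(dx):=\Lambda^{d/2}\E[Y'(\Lambda x)\Theta'(0)]\,dx.\]
The measures $\nu_\Lambda$ do not depend on $\eta$ or $\zeta$. By~\eqref{eq:cov} and~\eqref{eq:Theta}, their total variation is bounded. Let $\beta$ be any limit point of $\beta_{j-1}[\Psi]$, and pass to a further subsequence along which $\nu_\Lambda$ converges vaguely to a finite measure $\nu$. Then~\eqref{eq:key} becomes
\[\Big|\beta(\bar K_0\zeta)(0)\mathsf B+\int\zeta(\eta x)\,\nu(dx)\Big|\lesssim\eta^{1/4}.\]
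Let $\eta\downarrow0$. Since $\zeta(0)=0$, we get $\int\hat\zeta(k)\,\beta\widehat K_0(k)\mathsf B\,dk=0$. This holds for every real even $\hat\zeta\in C_c^\infty(B_{1/2}\setminus\{0\})$ with zero integral. So the even, $0$-homogeneous function $\beta\widehat K_0\mathsf B$ is constant. By~\eqref{eq:nonconst}, $\beta=0$.

\step4 Conclusion.

Steps 2 and 3 give $(\mathrm H_1)$. Since $T_1^\infty=M_1$, \eqref{eq:beta2} yields $\beta_1[\Psi]e=\Lambda^{d/2}\E[\Psi\,\mathcal G(Ye)]$. Choose $e$ with $\Gamma e\ne0$. By~\eqref{eq:avg}, $\Psi:=\Lambda^{d/2}\mathcal G(Ye)$ is a centered test family. As the covariance of $Y$ is integrable,
\[\beta_1[\Psi]e=\E[\Psi^2]\longrightarrow\Var\Big[\int\nabla\rho_2\cdot\Gamma e\Big]>0.\]
This contradicts $(\mathrm H_1)$.
\end{proof}

\section{Proof of the normal approximation result}\label{sec:normal}

The logarithms in~\cite{DO} come from the operator norm of $D^2X$, that is, from a supremum over all directions. Only the direction $DX(\xi_t)$ is needed, and it has good annealed bounds.

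\begin{proof}[Proof of Theorem~\ref{th:main}(v)]
Define $q\in(2,4)$ by $\frac1q=\frac12-\frac1{4d}$, and let $q'$ be its conjugate exponent. We shall prove that, for all random fields $\zeta,\zeta'$,
\begin{align}
\E|\la DX,\zeta\ra|&\lesssim\e^{\frac d2-\frac dq}\|\zeta\|_{\Ld^{q'}\Ld^{4/3}},\label{eq:D1}\\
\E|\la D^2X,\zeta\otimes\zeta'\ra|&\lesssim\e^{\frac dq}\|\zeta\|_{\Ld^q\Ld^4}\|\zeta'\|_{\Ld^2\Ld^2}.\label{eq:D2}
\end{align}

\step1 Reduction to~\eqref{eq:D1}--\eqref{eq:D2}.

By duality, these bounds give
\[\|DX\|_{\Ld^q\Ld^4}\lesssim\e^{\frac d2-\frac dq},\qquad\|D^2X\,\zeta\|_{\Ld^2\Ld^2}\lesssim\e^{\frac dq}\|\zeta\|_{\Ld^q\Ld^4}.\]
For fixed $\xi'$, apply the second one with $\zeta=DX(\xi_t)$. Square it and take $\E'$. Jensen's inequality, with $2\le q\le4$, then gives
\[\E'\E\|D^2X(\xi)DX(\xi_t)\|_{\Ld^2}^2\lesssim\e^{\frac{2d}q}\|DX\|_{\Ld^q\Ld^4}^2\lesssim\e^d.\]
The same bound holds with $\xi$ and $\xi_t$ interchanged, as this pair is exchangeable. The Poincar\'e inequality in $(\xi,\xi')$ thus bounds the variance of $\la DX(\xi),DX(\xi_t)\ra$ by $C\e^d$, uniformly in $t$. Hence $\Var[\Sigma(X,X)]\lesssim\e^d$, and Proposition~\ref{prop:mall} gives the claim.

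\medskip
In the remaining steps, $\partial_\zeta:=\la D\,\cdot\,,\zeta\ra$ and $\partial^2:=\la D^2\,\cdot\,,\zeta\otimes\zeta'\ra$. By~\eqref{eq:c0} and~\eqref{eq:conv}, the mixed norms of $[\partial_\zeta\Aa]_\infty$ are bounded by those of $\zeta$, and $|\partial^2\Aa|\lesssim|c_0*\zeta||c_0*\zeta'|$. The stochastic exponents in~\eqref{eq:D1}--\eqref{eq:D2} have reciprocals adding up to $\frac34<1$. All other factors have moments of every order, and Proposition~\ref{prop:CZ} loses arbitrarily little stochastic integrability. So we only track the spatial exponents.

\step2 The observable.

Here $X=\la g^\e,Kf^\e\ra$ with $f^\e=\e^{d/4}f(\e\cdot)$ and $g^\e=\e^{d/4}g(\e\cdot)$. By Proposition~\ref{prop:CZ}(i), both $[Kf^\e]_2$ and $[K^*g^\e]_2$ are $O(\e^{d/4-d/r})$ in $\Ld^r\Ld^p$, for all $1<r,p<\infty$. We have
\begin{align*}
\partial_\zeta X&=\la K^*g^\e,(\partial_\zeta\Aa)Kf^\e\ra,\\
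\partial^2X&=\big\la K^*g^\e,\big(\partial^2\Aa+(\partial_\zeta\Aa)K(\partial_{\zeta'}\Aa)+(\partial_{\zeta'}\Aa)K(\partial_\zeta\Aa)\big)Kf^\e\big\ra.
\end{align*}
H\"older's inequality with $r=2q$ gives~\eqref{eq:D1}. H\"older's inequality with $\frac2r=\frac12-\frac1q$, together with Proposition~\ref{prop:CZ}(i) for the inner $K$, gives~\eqref{eq:D2}.

\step3 The standard commutator.

We use the explicit formula of~\cite[Lemma~3.5]{DO} and integrate by parts the derivatives that fall on the fields $\psi^s$. This writes $X$ as a finite sum of terms
\begin{equation}\label{eq:terms}
\e^{\frac d2+s}\int\big(g_1(\e x)\cdot\Aa\psi^s(x)+g_2(\e x)\cdot\psi^s(x)\big)dx,\qquad0\le s\le n-1,
\end{equation}
where $g_1,g_2$ are deterministic, uniformly bounded, and supported in a fixed ball.

Let $\partial$ stand for $\partial_\zeta$ or $\partial^2$, and let $h^s:=\partial(\Aa\psi^s)-\Aa\partial\psi^s$. In the two cases,
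\[h^s=(\partial_\zeta\Aa)\psi^s,\qquad h^s=(\partial^2\Aa)\psi^s+(\partial_\zeta\Aa)\partial_{\zeta'}\psi^s+(\partial_{\zeta'}\Aa)\partial_\zeta\psi^s.\]
Differentiating~\eqref{eq:corr}, as in the proofs of~\cite[Lemmas~7.1 and~9.1]{DO}, gives
\begin{gather*}
\nabla\partial\varphi^{s+1}=K\big(h^s+(\Aa\partial\varphi^s-\partial\sigma^s)e\big),\qquad\partial\varphi^s=\triangle^{-1}\nabla\cdot(\nabla\partial\varphi^s),\\
\partial\sigma^s=-\triangle^{-1}\nabla\times\big(h^{s-1}+\Aa\partial\psi^{s-1}-\partial\sigma^{s-1}e\big),
\end{gather*}
with $\partial\varphi^0=\partial\sigma^0=0$.

Say that a field $h$ has \emph{index} $t\in(0,1)$ if $[h]_2$ is bounded, with spatial exponent $1/t$, by the norms of the directions involved. By Proposition~\ref{prop:CZ}, the operator $K$ preserves the index and $\nabla\triangle^{-1}$ lowers it by $\frac1d$. A field of index $t$ also has every smaller index, since $[h]_2(x)\lesssim\int_{B_3(x)}[h]_2$.

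Let $\zeta$ have spatial exponent $1/t$, with $t\in\{\frac1{q'},\frac12,\frac1q\}$. By induction on $s$, the fields $\partial_\zeta\psi^s$, $\partial_\zeta\varphi^s$, $\partial_\zeta\sigma^s$, and $\partial_\zeta(\Aa\psi^s)$ have index $t-\frac sd$. These indices are positive, because $\frac sd\le\frac12-\frac1{2d}<\frac1q$. Consequently, for $\partial=\partial^2$, the field $h^s$ has index $t-\frac sd$ with $t=\frac1q+\frac12<1$. The same induction then gives this index for the second derivatives.

In both cases, H\"older's inequality bounds the $\Ld^1(\Omega)$ norm of $\partial$ applied to~\eqref{eq:terms} by the norms of the directions times
\[C\e^{\frac d2+s}\,\e^{-d(1-t+\frac sd)}=C\e^{dt-\frac d2}.\]
The value $t=\frac1{q'}$ gives~\eqref{eq:D1}, and the value $t=\frac1q+\frac12$ gives~\eqref{eq:D2}.
\end{proof}

\end{document}
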